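\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\overline{F}}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Tr}{Tr}

\title[Linear hyperbolic groups with property (T)]{Linear hyperbolic groups with property (T) and quasi-isometric embeddings over valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
For every odd prime $p$ we construct infinite Gromov-hyperbolic groups with Kazhdan's property (T) that embed in $\SL_6(\F[s,t])$, where $\F$ is a finite field of characteristic $p$. Apart from groups virtually isomorphic to uniform lattices in $\mathsf{Sp}(n,1)$ or $\mathsf{F}_4^{(-20)}$, no infinite hyperbolic Kazhdan group seems to have been known to be linear.

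The embeddings are quasi-isometric over $k(t)$ with its Gauss valuation, for a suitable local field $k$. These groups therefore act properly and without distortion on five-dimensional Euclidean buildings. All of their real and complex representations have bounded image.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field with a discrete valuation, and write $\|g\|$ for the largest absolute value of an entry of $g\in\SL_n(K)$. As in \cite{Ts}, a subgroup of $\SL_n(K)$ is \emph{metrically proper} if each norm ball contains only finitely many of its elements. A finitely generated subgroup is \emph{quasi-isometrically embedded} if $\log(\|\gamma\|\cdot\|\gamma^{-1}\|)$ grows at least linearly with the word length of $\gamma$. Its orbit maps into the Bruhat--Tits building are then quasi-isometric embeddings. Our main example is $K=k(t)$, where $k$ is a nonarchimedean local field and $|\sum c_it^i|=\max|c_i|$ is the Gauss norm.

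Which hyperbolic groups arise in this way? Closed surface groups were obtained by Burger, Iozzi, Parreau and Pozzetti \cite{BIPP}. Recently Tsouvalas \cite{Ts} embedded every hyperbolic double of a free group along a cyclic subgroup quasi-isometrically in $\SL_5(k(t))\times\SL_5(k(t))$, for $k$ of characteristic different from $2$ and $3$. All these groups act geometrically on CAT(0) cube complexes \cite{HW}. In this paper we obtain hyperbolic groups with property (T), which fix a point in every finite-dimensional CAT(0) cube complex on which they act \cite{NR}.

The first obstacle is linearity itself. Hyperbolic Kazhdan groups are plentiful. They occur as random groups \cite{Zuk} and as groups acting on polyhedral complexes with expanding links \cite{BS,DJ,LMW,CCKW}. Some of them are not linear over any field \cite{Kap}, and some of the Kac--Moody--Steinberg groups of \cite{CCKW} are known to be residually finite. To our knowledge, however, the only infinite ones previously known to be linear are virtually isomorphic to uniform lattices in $\mathsf{Sp}(n,1)$ or $\mathsf F_4^{(-20)}$. The usual ways of proving that a hyperbolic group is linear, by amalgamation \cite{Sh,TT} or by cubulation \cite{Agol}, do not apply to a group with property (T).

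For each odd prime $p$ and each power $q\geq 500p^2$ of $p$, we define in \S\ref{prelim} an explicit finitely presented group $\Gamma_q$, generated by elements of order $p$ indexed by the flags of the projective plane over $\F_q$.

\begin{theorem}\label{main}
The group $\Gamma_q$ is infinite, Gromov-hyperbolic and has property \textup{(T)}. It embeds in $\SL_6(\F[s,t])$ for some finite field $\F$ of characteristic $p$.
\end{theorem}

We prove more precisely that the degree in $t$ of the matrix of $\gamma$ equals the word length of $\gamma$ for a natural generating set (Theorem \ref{degree}). This has the following consequence.

\begin{theorem}\label{qie}
Let $k$ be a nonarchimedean local field of odd characteristic $p$. Then $\Gamma_q$ embeds as a quasi-isometrically embedded subgroup of $\SL_6(k'(t))$ for some finite unramified extension $k'$ of $k$, and also of $\SL_d(k(t))$ for some $d$.
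\end{theorem}

Thus a hyperbolic group acting on a Euclidean building with quasi-isometrically embedded orbits need not be cubulated. The buildings in Theorem \ref{qie} are not locally compact. We do not know whether $\Gamma_q$ embeds discretely over a nonarchimedean local field.

\subsection*{Archimedean representations}
Over $\mathbb R$ and $\mathbb C$ the situation is the opposite one.

\begin{theorem}\label{fix}
Every isometric action of $\Gamma_q$ on a real Hilbert space or on a Hadamard manifold has a fixed point.
\end{theorem}

\begin{corollary}\label{cor}
For every odd prime $p$ there is a torsion-free hyperbolic group of cohomological dimension $2$ which has property \textup{(T)}, is linear in characteristic $p$, and has relatively compact image under every homomorphism to $\GL_n(\mathbb C)$, for every $n$.
\end{corollary}

Cubulated hyperbolic groups admit Anosov representations \cite{DFWZ}, as do uniform lattices in real Lie groups of rank one. The linear hyperbolic groups of Corollary \ref{cor} admit none, since they are not isomorphic to discrete subgroups of any $\GL_n(\mathbb R)$. Compare \cite{TT}, where linear hyperbolic groups with no discrete embedding in rank one are constructed.

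We briefly describe the construction and its antecedents. The generators of $\Gamma_q$ act as transvections, which commute when the two flags share a point or a line, in the manner of the Tits--Vinberg representation of a Coxeter group \cite{Vin}. These commuting transvections also satisfy many linear relations, because they depend on the flag through rational functions of bounded degree. The linear relations are those of a Tanner code \cite{Tan}, and $\Gamma_q$ is the associated solution group in the sense of \cite{CLS}. Codes on expanders with such a multiplicative structure appear in \cite{DLZ}. The relations force property (T) by a variant of Garland's method \cite{Gar,DJ,EJ}, which was extended to Hadamard manifolds in \cite{Wang,IN}.

Faithfulness is proved by examining the leading coefficient in $t$, as in \cite{Sh,Ts}. The difficulty is that this coefficient is a long product of singular matrices in characteristic $p$, where no positivity is available to prevent cancellation. We overcome it by weighting points and lines unequally, using the second variable $s$, and by using the Frobenius map to control the finite subgroups.

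\section{Preliminary lemmas}\label{prelim}

Throughout, $p$ is an odd prime, $q\geq500p^2$ is a power of $p$, and $\Fb$ is an algebraic closure of $F=\F_q$. Put $E=F^3$. A \emph{point} is an element of $\PP(E)$ and a \emph{line} is an element of $\PP(E^*)$. A \emph{flag} is a pair $a=(v,\phi)$ consisting of a point and a line with $\phi(v)=0$. The flags with a given point form a \emph{point panel}, and those with a given line form a \emph{line panel}. Each flag lies in one panel of each type. Two distinct panels are \emph{adjacent} if they share a flag.

The graph whose vertices are the panels and whose edges are the flags is the incidence graph of the projective plane. It is $(q+1)$-regular, it has girth $6$, and its eigenvalues are $\pm(q+1)$ and $\pm\sqrt q$.

Fix $F$-linear isomorphisms $\alpha:E\to\F_{q^3}$ and $\beta:E^*\to\F_{q^3}$, and regard them as linear forms with coefficients in $\F_{q^3}$. Let $N_\alpha$ and $N_\beta$ be the products of their three Galois conjugates. These are cubic forms over $F$ with no nontrivial zero over $F$. For a panel $\pi$ define
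\[
(U_\pi,\omega_\pi,N_\pi)=
\begin{cases}
(\{\psi\in E^*:\psi(v)=0\},\ \beta,\ N_\beta)&\text{if $\pi$ is the panel of the point $v$,}\\
(\ker\phi,\ \alpha,\ N_\alpha)&\text{if $\pi$ is the panel of the line $\phi$,}
\end{cases}
\]
the forms being restricted to the plane $U_\pi$. The flags of $\pi$ are identified with the $F$-points of the projective line $\PP(U_\pi)$. The form $\omega_\pi$ has a single zero $\infty_\pi$ on this line. It is defined over $\F_{q^3}$ but not over $F$, and its three conjugates are the zeros of $N_\pi$. We put
\[
\pi^+=\pi\cup\{\infty_\pi\}.
\]
For a point $\zeta$ of $\PP(U_\pi)$ over any extension of $F$, let $h_\zeta$ be a nonzero linear form vanishing at $\zeta$.

Let $\mathcal L_\pi$ be the $F$-vector space of rational functions $R/N_\pi^p$, where $R$ is a form of degree $3p$ on $U_\pi$. Evaluation at a flag $a\in\pi$ is an element $\delta_a$ of the dual space $\mathcal L_\pi^*$, and any $3p+1$ of these evaluations are linearly independent. Define additive groups
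\[
G_a=\F_p\,\delta_a,\qquad G_\pi=\sum_{a\in\pi}G_a\subset\mathcal L_\pi^* .
\]
An element of $G_\pi$ is \emph{mixed} if it lies in none of the subgroups $G_a$. Elements of $G_\pi$ are extended linearly to $\mathcal L_\pi\otimes\Fb$. Since they are $\F_p$-combinations of evaluations,
\begin{equation}\label{frob}
g(u^p)=g(u)^p\qquad\text{for } g\in G_\pi \text{ and } u=P/N_\pi \text{ with $P$ a cubic form over $F$.}
\end{equation}

We define $\Gamma=\Gamma_q$ to be the free product of the finite groups $G_\pi$, over all panels, modulo the relations identifying the two copies of $\delta_a$ for each flag $a$. We write $|\gamma|$ for word length with respect to the union of the images of the $G_\pi$. Products in $\Gamma$ are written multiplicatively.

\begin{lemma}\label{support}
Let $g\in G_\pi$ be mixed, let $\zeta\in\pi^+$, and let $\xi$ be an $\Fb$-point of $\PP(U_\pi)$. Suppose that
\[
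g\big(h_\zeta h_\xi P/N_\pi^p\big)=0
\]
for all forms $P$ of degree $3p-2$ over $\Fb$. Then $\zeta$ and $\xi$ are flags and $g\in G_\zeta+G_\xi$.
\end{lemma}

\begin{proof}
Let $I$ be the space of forms $R$ of degree $3p$ over $\Fb$ with $g(R/N_\pi^p)=0$. It is Galois invariant, so it contains the multiples of every conjugate of $h_\zeta h_\xi$. Two coprime binary forms of degree at most $2$ generate all forms of degree at least $3$. Hence $I$ contains the multiples of the greatest common divisor $h$ of these conjugates. The divisor of $h$ is Galois invariant and is contained in $\zeta+\xi$. As $\zeta$ has either one or three conjugates, every zero of $h$ is a flag.

If $h$ is constant, then $g=0$. If $h=h_a$, then $g=\lambda\delta_a$ with $\lambda=g(1)\in\F_p$. If $h=h_a^2$, choose $u=P/N_\pi$ with a simple zero at $a$. Then $g(u)^p=g(u^p)=0$ by \eqref{frob}. So $g$ kills every function vanishing at $a$, and again $g\in G_a$. None of these cases occurs, because $g$ is mixed.

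Therefore $\zeta,\xi$ are distinct flags, $h=h_\zeta h_\xi$, and $g=\lambda\delta_\zeta+\lambda'\delta_\xi$ for some $\lambda,\lambda'\in F$. Applying \eqref{frob} to a function $u$ with $u(\zeta)=1$ and $u(\xi)=0$ gives $\lambda=\lambda^p$. Likewise $\lambda'\in\F_p$.
\end{proof}

The next lemma is the usual estimate for the weights of a trace code.

\begin{lemma}\label{weil}
A nontrivial character of $G_\pi$ is trivial on $G_a$ for at most a proportion $\kappa:=0.47$ of the flags $a\in\pi$.
\end{lemma}

\begin{proof}
Write $\Tr$ for the trace from $F$ to $\F_p$. Every character of $G_\pi$ extends to $\mathcal L_\pi^*$, so it has the form $g\mapsto \exp(2\pi i\Tr(g(u))/p)$ for some $u\in\mathcal L_\pi$. It is trivial on $G_a$ exactly when $\Tr u(a)=0$. Let $Z$ be the number of such flags.

The function $u$ has at most one pole, namely the place $N_\pi=0$ of degree $3$, and its order is at most $p$. The residue field of this place is perfect. So by subtracting a suitable $h^p-h$ with $h=P/N_\pi$, which does not change $\Tr u$ on $\pi$, we may assume that the pole has order $m\leq p-1$. If $m=0$, then $u$ is constant, and $Z=0$ because the character is nontrivial.

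If $m\geq1$, the Artin--Schreier curve $Y^p-Y=u$ is geometrically irreducible of genus $\frac12(p-1)(3m+1)$, which is at most $\frac12(p-1)(3p-2)$; see \cite[Prop.~3.7.8]{St}. It has $p$ rational points above each flag with $\Tr u(a)=0$. The Hasse--Weil bound gives $pZ\leq q+1+(p-1)(3p-2)\sqrt q$, so
\[
\frac{Z}{q+1}\leq\frac1p+\frac{3p}{\sqrt q}\leq\frac13+\frac3{\sqrt{500}}<0.47.\qedhere
\]
\end{proof}

\section{A faithful representation}\label{rep}

\subsection{The representation}
Put $V=(E\oplus E^*)\otimes\Fb$. From now on each point is represented by the vector $v$ with $\alpha(v)=1$, and each line by the covector $\phi$ with $\beta(\phi)=1$. A flag $a=(v,\phi)$ thus determines a vector $w_a=(v,\phi)\in V$. We identify $U_\pi\otimes\Fb$ with a plane $V_\pi\subset V$ by
\begin{equation}\label{planes}
\psi\mapsto(\beta(\psi)v,\psi)\qquad\text{or}\qquad y\mapsto(y,\alpha(y)\phi),
\end{equation}
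according as $\pi$ is the panel of $v$ or of $\phi$. Under this identification a flag $a\in\pi$ corresponds to $[w_a]$.

Let $s$ be an indeterminate. We extend scalars to $\Fb(s)$ without changing notation, and equip $V$ with the nondegenerate bilinear form
\[
\big\langle(y,\psi),(y',\psi')\big\rangle=\psi'(y)+s\,\psi(y').
\]
This form is not symmetric. It vanishes identically on each $V_\pi\times V_\pi$.

Let $f$ be a form of bidegree $(3p-2,3p-2)$ on $E\times E^*$ with coefficients in $\Fb$, to be chosen below. For a flag $a=(v,\phi)$ define
\[
\theta(a)=\frac{f(v,\phi)}{N_\alpha(v)^pN_\beta(\phi)^p},\qquad e_a(z)=\theta(a)\langle z,w_a\rangle w_a\quad(z\in V).
\]
Let $f_\pi$ be the restriction to $U_\pi$ of $f(v,\cdot)/N_\alpha(v)^p$ or of $f(\cdot,\phi)/N_\beta(\phi)^p$, according to the type of $\pi$. Each $g\in G_\pi$ defines a symmetric bilinear form on $V_\pi^*$, with coefficients in $\Fb$, by
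\[
B_g(h,h')=g\big(f_\pi hh'/N_\pi^p\big).
\]
Define a linear map $e_g:V\to V_\pi$ by the rule
\[
h'(e_gz)=B_g\big(\langle z,\cdot\rangle|_{V_\pi},\,h'\big)\qquad\text{for all }h'\in V_\pi^*.
\]
The map $g\mapsto e_g$ is additive, and $e_ge_{g'}=0$ for $g,g'\in G_\pi$ because $V_\pi$ is isotropic. For $g=\delta_a$ we have $B_g(h,h')=\theta(a)h(w_a)h'(w_a)$, so $e_g=e_a$ for both panels containing $a$. Consequently
\[
\rho(g)=\mathrm I+t\,e_g\qquad(g\in G_\pi)
\]
defines a homomorphism $\rho:\Gamma\to\SL_6(\F[s,t])$, where $\F$ is any finite field containing $\F_{q^3}$ and the coefficients of $f$.

If $B_g$ is nondegenerate, the equation $B_g(h_\zeta,h_{\iota_g(\zeta)})=0$ defines a projective involution $\iota_g$ of $\PP(V_\pi)$, with coefficients in $\Fb$. If moreover $\langle z,\cdot\rangle$ is nonzero on $V_\pi$ with kernel $\eta$, then
\begin{equation}\label{iota}
e_gz\neq0\qquad\text{and}\qquad[e_gz]=\iota_g(\eta).
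\end{equation}

Suppose that $\pi$ is the panel of a line $\phi$, that $\pi'$ is the panel of a point $v'$, and that they are not adjacent. Let $\mu:\PP(V_\pi)\to\PP(V_{\pi'})$ be the perspectivity sending $y\in\ker\phi$ to the line through $y$ and $v'$. It is defined over $F$, so it maps $\pi$ bijectively onto $\pi'$.

\begin{lemma}\label{generic}
The form $f$ can be chosen so that $\theta(a)\neq0$ for every flag $a$, and so that the following hold for every panel $\pi$ and every mixed $g\in G_\pi$.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The form $B_g$ is nondegenerate.
\item If $\zeta,\xi\in\pi^+$ and $\iota_g(\zeta)=\xi$, then $\zeta$ and $\xi$ are flags and $g\in G_\zeta+G_\xi$.
\item Suppose that $\pi$ is a line panel, that $\pi'$ is a point panel not adjacent to it, and that $g'\in G_{\pi'}$ is mixed. If $\zeta\in\pi^+$ and $\iota_g(\zeta)\notin\pi$, then $\iota_{g'}\big(\mu(\iota_g(\zeta))\big)\notin\pi'^+$.
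\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many conditions, so it suffices to show that each holds on a nonempty Zariski open set of forms $f$. This is clear for $\theta(a)\neq0$.

Let $\pi,\pi'$ be the panels of $\phi$ and $v'$, with $\phi(v')\neq0$. The forms
\[
f(y,\psi)=P(y)\,\psi(v')^{3p-2}+\phi(y)^{3p-2}P'(\psi)
\]
show that $f\mapsto(f_\pi,f_{\pi'})$ is onto the space of pairs of binary forms of degree $3p-2$. In particular $f\mapsto f_\pi$ is onto for every panel. Lemma \ref{support} now gives the following statement for mixed $g\in G_\pi$.

\smallskip
$(*)$ If $\zeta\in\pi^+$, if $\xi$ is an $\Fb$-point, and if $B_g(h_\zeta,h_\xi)=0$ for all $f$, then $\zeta$ and $\xi$ are flags and $g\in G_\zeta+G_\xi$.
\smallskip

The form $B_g$ depends linearly on $f$. A linear space of singular symmetric $2\times2$ matrices has dimension at most one, since a smooth conic contains no line. So if $B_g$ were degenerate for all $f$, some $h_\xi$ would lie in the radical of $B_g$ for all $f$. This contradicts $(*)$ with $\zeta=\infty_\pi$, and (G1) follows. For each of the finitely many pairs $\zeta,\xi\in\pi^+$, either the conclusion of $(*)$ holds or $B_g(h_\zeta,h_\xi)\neq0$ for generic $f$. This gives (G2).

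Finally consider (G3). Where it is defined, $\iota_g(\zeta)$ is a rational function of $f_\pi$. If this function is constant, then its value is a flag by $(*)$, and there is nothing to prove. Otherwise, for each $\zeta'\in\pi'^+$, the point $\mu(\iota_g(\zeta))$ is a nonconstant function of $f_\pi$, whereas $\iota_{g'}(\zeta')$ is a function of $f_{\pi'}$. These variables are independent, so the two points differ for generic $f$. Since $\iota_{g'}$ is an involution, this is (G3).
\end{proof}

Fix such an $f$. Then $e_g\neq0$ for every nonzero $g\in G_\pi$, so each $G_\pi$ embeds in $\Gamma$.

\subsection{Passing from one panel to the next}
A point $\xi$ of $\PP(V_\pi)$ over $\Fb(s)$ has a reduction $\bar\xi$ at $s=0$, which is a point over $\Fb$. We say that $\xi$ \emph{is a flag} if it equals one of the $q+1$ constant points of $\pi$. This is stronger than saying that $\bar\xi$ is a flag, and the distinction is essential below. Call $\xi$ \emph{admissible} if one of the following holds:
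\begin{itemize}
\item $\pi$ is a point panel and $\bar\xi\neq\infty_\pi$;
\item $\pi$ is a line panel, and either $\xi$ is a flag or $\bar\xi$ is not a flag.
\end{itemize}
Flags are admissible, and so are points with $\bar\xi\notin\pi^+$.

\begin{lemma}\label{transition}
Let $\pi\neq\pi'$ be panels and let $\xi=[z]\in\PP(V_\pi)$ be admissible. Let $\ell$ be the restriction of $\langle z,\cdot\rangle$ to $V_{\pi'}$. If $\ell\neq0$, let $\eta\in\PP(V_{\pi'})$ be its kernel.
\begin{enumerate}
\item Suppose that $\pi$ and $\pi'$ share a flag $b$. If $\xi\neq b$, then $\ell\neq0$ and $\eta=b$.
\item Suppose that $\pi$ and $\pi'$ are not adjacent. Then $\ell\neq0$. If $\eta$ is a flag, then $\xi$ is a flag lying in a common panel with $\eta$. Moreover:
\begin{enumerate}
\item if $\pi'$ is a line panel, then $\eta$ is a flag or $\bar\eta=\infty_{\pi'}$;
\item if $\pi$ and $\pi'$ are point panels, then $\bar\eta$ is a flag;
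\item if $\pi$ is a line panel and $\pi'$ is a point panel, then $\bar\eta=\mu(\bar\xi)$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates \eqref{planes}, with primes for $\pi'$, and scale $z$ so that it is regular and nonzero at $s=0$. In the four possible cases, $\ell$ is given by
\begin{align}
\text{point to point:}&\qquad \psi'\mapsto\beta(\psi)\,\psi'(v)+s\,\beta(\psi')\,\psi(v'),\label{PP}\\
\text{line to line:}&\qquad y'\mapsto\alpha(y')\,\phi'(y)+s\,\alpha(y)\,\phi(y'),\label{LL}\\
\text{point to line:}&\qquad y'\mapsto\beta(\psi)\,\alpha(y')\,\phi'(v)+s\,\psi(y'),\label{PL}\\
\text{line to point:}&\qquad \psi'\mapsto\psi'(y)+s\,\alpha(y)\,\beta(\psi')\,\phi(v').\label{LP}
\end{align}

For adjacent panels, \eqref{PL} becomes $s\,\psi(y')$ and \eqref{LP} becomes $\psi'(y)$. Each is a pairing of rank one whose left and right kernels are the common flag. This proves (1). Assume from now on that the panels are not adjacent.

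In \eqref{PP}, admissibility says that $\beta(\psi)$ is nonzero at $s=0$. So $\bar\eta$ is the flag $(v',\phi_0)$, where $\phi_0$ is the line through $v$ and $v'$. If $\eta$ is a flag, it equals $\bar\eta$. Substituting $\psi'=\phi_0$ then gives $\psi(v')=0$, so $\xi=(v,\phi_0)$. Both flags lie in the panel of $\phi_0$.

In \eqref{LL}, let $v_0$ be the common point of $\phi$ and $\phi'$. If $\xi=(v_0,\phi)$, then $\ell$ is a nonzero multiple of $y'\mapsto\phi(y')$. So $\eta=(v_0,\phi')$, and both flags lie in the panel of $v_0$. If $\xi\neq(v_0,\phi)$, then admissibility gives $\bar\xi\neq(v_0,\phi)$. So $\phi'(y)$ is nonzero at $s=0$, and $\bar\eta=\infty_{\pi'}$.

In \eqref{PL}, the factor $\beta(\psi)\phi'(v)$ is nonzero at $s=0$, so $\bar\eta=\infty_{\pi'}$.

In \eqref{LP}, setting $s=0$ shows that $\ell\neq0$ and $\bar\eta=\mu(\bar\xi)$. Suppose that $\eta$ is a flag. Then $\bar\xi$ is a flag, so $\xi$ is a flag by admissibility. With normalized representatives for these two flags, \eqref{LP} gives $\psi'(y)+s\,\phi(v')=0$, where $\psi'(y)$ and $\phi(v')$ are constants. This is impossible since $\phi(v')\neq0$. So in this case $\eta$ is never a flag.
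\end{proof}

\subsection{The leading coefficient}

\begin{theorem}\label{degree}
For every $\gamma\in\Gamma$, the matrix $\rho(\gamma)$ has degree exactly $|\gamma|$ in $t$. In particular $\rho$ is faithful.
\end{theorem}

\begin{proof}
Let $n=|\gamma|\geq1$, and write $\gamma=g_n\cdots g_1$ with $g_j\in G_{\pi_j}$. Put $\gamma_j=g_j\cdots g_1$. By minimality, $|\gamma_j|=j$, each $g_j$ is nontrivial, and consecutive panels are distinct. The degree of $\rho(\gamma)$ is at most $n$, and the coefficient of $t^n$ is $e_{g_n}\cdots e_{g_1}$. We must show that this product is nonzero.

Choose $z_0\in V$ such that $\langle z_0,\cdot\rangle$ is nonzero on $V_{\pi_1}$ with kernel $\infty_{\pi_1}$, and put $z_j=e_{g_j}z_{j-1}\in V_{\pi_j}$. We prove the following statements by induction on $j\geq1$.
\begin{enumerate}[label=(\roman*)]
\item The vector $z_j$ is nonzero, and $\xi_j:=[z_j]$ is admissible.
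\item If $\xi_j$ is a flag $a$, then $\gamma_j=x\gamma'$ with $x\in G_a$ and $|\gamma'|\leq j-1$.
\item If $\pi_j$ is a line panel and $\xi_j$ is not a flag, then $g_j$ is mixed and $\bar\xi_j=\iota_{g_j}(\zeta)$ for some $\zeta\in\pi_j^+$.
\end{enumerate}
Let $j\geq1$, and if $j\geq2$ assume these statements for $j-1$.

First, $\langle z_{j-1},\cdot\rangle$ is nonzero on $V_{\pi_j}$. Otherwise $j\geq2$, and by Lemma \ref{transition} the point $\xi_{j-1}$ is a flag $b\in\pi_j$. By (ii) we would have $\gamma_j=(g_jx)\gamma'$ with $g_jx\in G_{\pi_j}$ and $|\gamma'|\leq j-2$, contradicting $|\gamma_j|=j$.

Let $\eta$ be the kernel of this functional. We claim that
\begin{equation}\label{absorb}
\text{if $\eta$ is a flag $b$, then $|x\gamma_{j-1}|\leq j-1$ for all $x\in G_b$.}
\end{equation}
Here $j\geq2$, since $\eta=\infty_{\pi_1}$ when $j=1$. If $\pi_{j-1}$ and $\pi_j$ are adjacent, then $b$ is their common flag, and $xg_{j-1}\in G_{\pi_{j-1}}$. If they are not adjacent, Lemma \ref{transition}(2) says that $\xi_{j-1}$ is a flag $b'$ lying in a common panel with $b$. By (ii), $\gamma_{j-1}=x'\gamma'$ with $x'\in G_{b'}$ and $|\gamma'|\leq j-2$, and $xx'$ lies in the group of that common panel. This proves \eqref{absorb}.

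\smallskip
\noindent\emph{Case 1. $g_j\in G_a$ for some $a\in\pi_j$.} Since $|g_j\gamma_{j-1}|=j$, the claim \eqref{absorb} gives $\eta\neq a$. Hence $z_j$ is a nonzero multiple of $w_a$, and (i)--(iii) hold.

\smallskip
In the remaining cases $g_j$ is mixed. By (G1) and \eqref{iota} we have $z_j\neq0$ and $\xi_j=\iota_{g_j}(\eta)$. Since $\iota_{g_j}$ has constant coefficients, also $\bar\xi_j=\iota_{g_j}(\bar\eta)$.

\smallskip
\noindent\emph{Case 2. $g_j$ is mixed and $\bar\eta\notin\pi_j^+$.} By Lemma \ref{transition}, $\pi_{j-1}$ is a line panel, $\pi_j$ is a point panel not adjacent to it, and $\bar\eta=\mu(\bar\xi_{j-1})$ with $\bar\xi_{j-1}\notin\pi_{j-1}$. Statement (iii) for $j-1$ and (G3) give $\bar\xi_j\notin\pi_j^+$. So (i) holds, and (ii) and (iii) are vacuous.

\smallskip
\noindent\emph{Case 3. $g_j$ is mixed and $\bar\eta\in\pi_j^+$.} Statement (iii) holds with $\zeta=\bar\eta$. If $\bar\xi_j\notin\pi_j^+$, then (i) holds and (ii) is vacuous. Otherwise (G2) shows that $b:=\bar\eta$ and $a:=\bar\xi_j$ are flags, and that $g_j=xx'$ with $x\in G_a$ and $x'\in G_b$. Since $\iota_{g_j}$ is a bijection taking $b$ to $a$, the point $\xi_j$ is a flag if and only if $\eta=b$. In that event \eqref{absorb} gives $|x'\gamma_{j-1}|\leq j-1$, which proves (ii).

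It remains to check admissibility. If $\pi_j$ is a point panel, it holds because $\bar\xi_j=a\neq\infty_{\pi_j}$. If $\pi_j$ is a line panel, then $\bar\eta=b\neq\infty_{\pi_j}$, so Lemma \ref{transition} shows that $\eta$ is a flag. Thus $\eta=b$ and $\xi_j=a$, which is admissible.

\smallskip
This completes the induction, and $z_n=e_{g_n}\cdots e_{g_1}z_0\neq0$.
\end{proof}

\section{Hyperbolicity, fixed points and proofs of the main theorems}

\begin{proposition}\label{hyp}
The group $\Gamma$ is infinite and acts properly and cocompactly on a two-dimensional $\mathrm{CAT}(-1)$ complex.
\end{proposition}

\begin{proof}
Let $a=(v,\phi)$ and $b=(v',\phi')$ be flags with $\phi'(v)\neq0$ and $\phi(v')\neq0$. Then
\[
\operatorname{tr}\rho(\delta_a\delta_b)=6+t^2\,\theta(a)\theta(b)\langle w_a,w_b\rangle\langle w_b,w_a\rangle
\]
is not algebraic over $\F_p$. So $\delta_a\delta_b$ has infinite order.

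Consider the poset consisting of a least element $o$, the flags and the panels, with $a<\pi$ when $a\in\pi$. Its geometric realization is a cone, and so is simply connected. The groups $1$, $G_a$ and $G_\pi$ form a simple complex of groups over this poset, with direct limit $\Gamma$, and they all embed in $\Gamma$. By \cite[II.12.18, II.12.20]{BH}, its development is a simply connected $2$-complex on which $\Gamma$ acts cocompactly with finite stabilizers.

Give each triangle $o<a<\pi$ the metric of the hyperbolic triangle with angles $30^\circ$, $90^\circ$ and $45^\circ$ at $o$, $a$ and $\pi$ respectively. There are three kinds of vertex links.
\begin{itemize}
\item The link of $o$ is the barycentric subdivision of the incidence graph, and has girth $12$.
\item The link of $a$ is the complete bipartite graph $K_{p,2}$, and has girth $4$.
\item The link of $\pi$ is the bipartite graph joining each element of $G_\pi$ to the cosets of the subgroups $G_a$ that contain it. A cycle of length $4$ or $6$ would give a linear relation among two or three distinct evaluations $\delta_a$. So its girth is at least $8$.
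\end{itemize}
Every embedded cycle in a link therefore has total angle at least $360^\circ$. The link condition and the Cartan--Hadamard theorem \cite[II.5.6, II.4.1]{BH} show that the complex is $\mathrm{CAT}(-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fix}]
Let $\Gamma$ act isometrically on $X$, a real Hilbert space or a Hadamard manifold. For $z\in X$, the inverse $\log_z$ of the exponential map is $1$-Lipschitz and preserves distances to $z$. The fixed sets $X_\pi$ and $X_a$ of the finite groups $G_\pi$ and $G_a$ are nonempty, closed and totally geodesic, and $X_\pi\subset X_a$ when $a\in\pi$. Write $z_\pi$ and $z_a$ for the nearest point projections of $z$ to these sets. With $\av$ denoting the uniform average, put
\[
y_\pi=\log_zz_\pi,\qquad\Phi(z)=\av_\pi d(z,X_\pi)^2=\av_\pi\|y_\pi\|^2 .
\]
The function $\Phi$ is differentiable, with gradient $-2\av_\pi y_\pi$. It suffices to find a zero of $\Phi$.

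Fix $z$ and $\pi$. Let $H$ be the tangent space at $z_\pi$, which is an orthogonal representation of $G_\pi$, and let $P_a$ be the orthogonal projection onto its $G_a$-fixed vectors. Put $u=\log_{z_\pi}z$ and $u_a=\log_{z_\pi}z_a$ for $a\in\pi$. Then $u$ is orthogonal to the $G_\pi$-fixed vectors, and $P_au_a=u_a$. Since $z_a$ is the projection of $z$ to a convex set containing $z_\pi$,
\[
\|u\|^2\geq d(z,z_a)^2+\|u_a\|^2\geq\|u-u_a\|^2+\|u_a\|^2 .
\]
Expanding the right side gives $\|u_a\|^2\leq u\cdot u_a$, and hence $d(z_\pi,z_a)=\|u_a\|\leq\|P_au\|$. Decomposing the complexification of $H$ into characters of $G_\pi$ and applying Lemma \ref{weil}, we obtain
\begin{equation}\label{local}
\av_{a\in\pi}d(z_\pi,z_a)^2\leq\av_{a\in\pi}\|P_au\|^2\leq\kappa\,\|u\|^2=\kappa\,d(z,X_\pi)^2 .
\end{equation}

If $\pi$ and $\pi'$ are the two panels containing a flag $a$, then
\[
\|y_\pi-y_{\pi'}\|^2\leq d(z_\pi,z_{\pi'})^2\leq2\,d(z_\pi,z_a)^2+2\,d(z_{\pi'},z_a)^2 .
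\]
Averaging over all flags and using \eqref{local} gives $\av_a\|y_\pi-y_{\pi'}\|^2\leq4\kappa\,\Phi(z)$. On the other hand, the second largest normalized eigenvalue of the incidence graph is $\lambda=\sqrt q/(q+1)<0.02$. Its Poincar\'e inequality reads
\[
\av_a\|y_\pi-y_{\pi'}\|^2\geq2(1-\lambda)\Big(\Phi(z)-\big\|\av_\pi y_\pi\big\|^2\Big).
\]
Combining the two estimates,
\[
\big\|\av_\pi y_\pi\big\|^2\geq\Big(1-\frac{2\kappa}{1-\lambda}\Big)\Phi(z)\geq\frac{\Phi(z)}{25}.
\]
So the gradient of $\sqrt\Phi$ has norm at least $\frac15$ wherever $\Phi>0$. By Ekeland's variational principle \cite{Ek}, there is $z\in X$ with $\sqrt{\Phi(z')}\geq\sqrt{\Phi(z)}-\frac1{10}d(z,z')$ for all $z'\in X$. At this point $\Phi$ must vanish. Then $z$ is fixed by every $G_\pi$, and hence by $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\Gamma$ is infinite and hyperbolic by Proposition \ref{hyp}. It has property (T) by Theorem \ref{fix} and the Delorme--Guichardet theorem \cite[Thm.~2.12.4]{BHV}. It embeds in $\SL_6(\F[s,t])$ by Theorem \ref{degree}.
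\end{proof}

\begin{proof}[Proof of Theorem \ref{qie}]
Let $k'$ be a finite unramified extension of $k$ containing $\F$, and let $\varpi$ be a uniformizer of $k$. Let $\rho':\Gamma\to\SL_6(k'(t))$ be obtained from $\rho$ by substituting $\varpi$ for $s$ and $\varpi^{-2}t$ for $t$.

Let $n=|\gamma|$. By Theorem \ref{degree}, the coefficient of $t^n$ in $\rho(\gamma)$ has a nonzero entry $Q(s)\in\F[s]$. Its degree is at most $n$, because the entries of each $e_g$ have degree at most one in $s$. Hence $|Q(\varpi)|\geq|\varpi|^n$, and the Gauss norm satisfies
\[
\|\rho'(\gamma)\|\geq|\varpi|^{-2n}\,|Q(\varpi)|\geq|\varpi|^{-|\gamma|}.
\]
The same bound holds for $\gamma^{-1}$, so $\rho'$ is faithful and its image is quasi-isometrically embedded.

Restriction of scalars from $\F$ to $\F_p$ turns $\rho$ into a representation in $\SL_d(\F_p[s,t])$ with $d=6[\F:\F_p]$, and does not change degrees in $s$ or $t$. The same substitution then gives the statement over $k(t)$.
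\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Being finitely generated and linear, $\Gamma$ is residually finite. Being hyperbolic, it has finitely many conjugacy classes of torsion elements. So it has a torsion-free subgroup $\Gamma_0$ of finite index, which is hyperbolic, linear and has property (T). By Proposition \ref{hyp}, $\Gamma_0$ acts freely on a contractible $2$-complex. It is nontrivial and not free, so its cohomological dimension is $2$.

A representation of $\Gamma_0$ over $\mathbb C$ induces one of $\Gamma$, say in $\GL_m(\mathbb C)$. By Theorem \ref{fix}, $\Gamma$ fixes a point of the Hadamard manifold $\GL_m(\mathbb C)/\mathsf U(m)$. So the induced representation has relatively compact image, and therefore so does the original one.
\end{proof}

\begin{remarks}
(1) It matters that $G_\pi$ is the $\F_p$-span of the evaluations and not all of $\mathcal L_\pi^*$. The full dual space contains the derivative $g$ at a flag $a$. If $\pi'$ is the other panel through $a$, this element satisfies $e_{g''}e_ge_{g'}=0$ for all $g',g''\in G_{\pi'}$, so the argument of Theorem \ref{degree} would break down. The identity \eqref{frob} is what excludes such elements.

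(2) The assumption that $p$ is odd is used only to obtain $\kappa<\frac12$ in Lemma \ref{weil}. Theorem \ref{degree} and Proposition \ref{hyp} do not depend on that estimate.

(3) For fixed $p$, the groups $\Gamma_q$ fall into infinitely many isomorphism classes. Indeed $\Gamma_q$ contains the finite group $G_\pi$, of order greater than $q$, while the finite subgroups of a given hyperbolic group have bounded order.
\end{remarks}

\subsection*{AI Disclosure}
This article, including its proofs, was written by an AI system, taking \cite{Ts} as its starting point.

\end{document}
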